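\documentclass[11pt]{amsart}

\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\inter}{int}

\title{Tsirelson's Bound and Squares in Symmetric Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tsirelson's bound $2\sqrt2$ limits the value of the CHSH expression in quantum theory. It is also responsible for the factor $1/\sqrt2$ between the smallest and the largest operator system over a square. Both statements make sense for an arbitrary convex cone in place of the positive semidefinite matrices, and we determine when they are true. A finite-dimensional proper cone obeys Tsirelson's bound for every choice of order unit if and only if it is symmetric, i.e.~the cone of squares of a Euclidean Jordan algebra. No homogeneity, self-duality or smoothness is assumed. As a consequence, the symmetric cones are the only cones that have the Lorentz factorization property with the cone over a square. This is the converse to a theorem of Aubrun, La Piana and M\"uller-Hermes.
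\end{abstract}

\maketitle

\section{Introduction and Preliminaries}

Symmetric cones are the cones behind linear, second-order and semidefinite programming, and they include the state cones of classical and quantum systems (see \cite{fk} for the general theory). One of their quantitative features is Tsirelson's bound \cite{tsi}: the CHSH expression \cite{chsh} is at most $2\sqrt2$ in quantum theory, although the value $4$ is compatible with no-signaling. Since Popescu and Rohrlich \cite{pr} drew attention to this gap, it has been asked how much of quantum theory is encoded in the number $2\sqrt 2$; see \cite{dg} for recent work. The bound is closely tied to the amount of noise that makes two binary measurements compatible \cite{busch, sb}, and to inclusion constants of spectrahedra \cite{bjn, pss}. It is also known to hold, for a fixed order unit, in theories far from quantum theory, such as certain regular polygons \cite{jgbb, sb}. So it does not appear to carry much structural information. We show that it does, as soon as it is required for \emph{all} order units: it then forces the cone to be symmetric.

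There is a second way to look at this result. Aubrun, La Piana and M\"uller-Hermes \cite{alm} study pairs of cones between which every positive map is a sum of maps factoring through Lorentz cones. They prove that the cone over a square and a symmetric cone always form such a pair. To our knowledge it was open whether the square has any other partner, and only special classes of cones had been excluded. We show that it has none. In fact a single linear inequality, which holds for all maps factoring through Lorentz cones, already rules out every cone that is not symmetric.

Our setting resembles that of Fritz, Netzer and Thom \cite[Theorem~4.7]{fnt}. To separate the smallest from the largest operator system of a polyhedral cone, they reduce to a square, and then use that this square is inscribed in a whole one-parameter family of ellipses, each of which gives a tight test. The rigidity comes from equality persisting along the family. We keep the square, but replace the positive semidefinite matrices by an unknown cone. Tsirelson's bound then implies that a certain one-parameter family of norms is convex, and the circular cone is the case in which it is constant. Wherever the boundary of the unknown cone is curved, we find such a family that is bounded, hence constant. This forces the boundary to consist of exact parabolas.

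Other characterizations of symmetric cones start from self-duality and facial homogeneity \cite{connes}, from spectrality together with further axioms \cite{as, bh}, or from an order-reversing map \cite{walsh}. Here no map and no symmetry is given in advance. The normal form that we reach is a Siegel domain as in Vinberg's theory \cite{vin}, and the one-parameter groups we obtain from it are of the kind used in \cite{as, connes}. At the other end of the scale, the cones that do not exceed the classical bound $2$ are the simplex cones, by Namioka and Phelps \cite{np}; see \cite{alpp} for a far-reaching extension.

The paper is organized as follows. We first translate Tsirelson's bound into a convexity property (Proposition~\ref{convex}). We then show that this property makes the dual cone a paraboloid, when it is viewed from a suitable extreme ray (Theorem~\ref{siegel}). This produces enough automorphisms to prove the main result (Theorem~\ref{main}). In Section~\ref{sec_app} we deduce the optimal scaling factor for inclusion of squares (Corollary~\ref{scaling}) and solve the factorization problem (Theorem~\ref{lfp}).

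Let us fix the notation. Throughout, $V\neq 0$ is a finite-dimensional real vector space, and $C\subseteq V$ is a \emph{proper} cone, i.e.~closed, convex, salient and with nonempty interior. We order $V$ by $C$, and $V^*$ by the dual cone $C^*$. The notation $\pm x\leq u$ means that both inequalities hold. We fix a Euclidean norm $|\cdot|$ on $V$, and use the same symbol for the dual norm.

\begin{definition}
A \emph{square in $C$} is a triple $(x_0,x_1,u)\in V^3$ with $\pm x_0\leq u$ and $\pm x_1\leq u$. The cone of all squares in $C$ is denoted by $\mathcal S^{\max}(C)$. It contains the closed cone
$$
\mathcal S^{\min}(C):=\Bigl\{\sum_{\sigma\in\{\pm1\}^2}(\sigma_0c_\sigma,\sigma_1c_\sigma,c_\sigma)\Bigm| c_\sigma\in C\Bigr\}.
$$
\end{definition}

For the positive semidefinite $s\times s$-matrices, these are the $s$-th levels of the largest and the smallest operator system over the square, in the terminology of \cite{fnt}.

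\begin{definition}
The \emph{CHSH constant} $\beta(C)$ is the smallest number such that
$$
g_0(x_0+x_1)+g_1(x_0-x_1)\leq\beta(C)\,f(u)
$$
for all squares $(x_0,x_1,u)$ in $C$ and $(g_0,g_1,f)$ in $C^*$. For $\alpha\in(0,\pi/2)$, we say that $C$ has \emph{property $(T_\alpha)$} if all such squares satisfy
\begin{equation}\label{T}
g_0(x_0\cos\alpha+x_1\sin\alpha)+g_1(x_0\cos\alpha-x_1\sin\alpha)\leq 2f(u).
\end{equation}
\end{definition}

\begin{remark}\label{basic}
(i) If $\pm x\leq u$ and $\pm g\leq f$, then
$$
2f(u)-2g(x)=(f-g)(u+x)+(f+g)(u-x)\geq0 .
$$
We will use the resulting inequality $g(x)\leq f(u)$ without further mention. It shows $\beta(C)\leq4$. Clearly $\beta(C)=\beta(C^*)\geq 2$, and $(T_{\pi/4})$ is Tsirelson's bound $\beta(C)\leq2\sqrt2$.

(ii) Consider a Bell test in which Bob's system has state cone $C$, and Alice's system is arbitrary. Her two binary measurements leave Bob with the unnormalized states $\frac12(u\pm x_i)$. His effects are $\frac12(f\pm g_j)$, where $f$ is a filter that does not depend on $j$. So $\beta(C)$ is the supremum of the CHSH values that can occur, conditioned on passing the filter.
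\end{remark}

The cone $C$ is \emph{homogeneous} if its group ${\rm Aut}(C)$ of linear automorphisms acts transitively on $\inter C$. It is \emph{symmetric} if it is moreover self-dual for some inner product. By the Koecher--Vinberg Theorem \cite[Chapter~III]{fk}, the symmetric cones are exactly the sets $\{x^2\mid x\in V\}$, where $V$ is a Euclidean Jordan algebra. They are thus the direct sums of Lorentz cones, of cones of positive semidefinite real, complex or quaternionic matrices, and of copies of one exceptional cone.

\section{A Convexity Criterion}

In this section we reformulate property $(T_\alpha)$ in the way it will be used later. We begin with the easy direction of the main result, which is essentially Tsirelson's.

\begin{proposition}\label{easy}
A symmetric cone has property $(T_\alpha)$ for all $\alpha$.
\end{proposition}

\begin{proof}
By continuity we can assume $u\in\inter C$, and by homogeneity that $u=\one$ is the unit of the Jordan algebra. Then $x_0^2\leq\one$ and $x_1^2\leq\one$ by the spectral theorem. The elements $y_j:=x_0\cos\alpha+(-1)^jx_1\sin\alpha$ thus satisfy $y_0^2+y_1^2\leq2\cdot\one$. From $(\one\mp y_j)^2\geq0$ we get $\pm y_j\leq\frac12(\one+y_j^2)$, and so
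\[
g_0(y_0)+g_1(y_1)\leq\tfrac12f(2\cdot\one+y_0^2+y_1^2)\leq2f(\one).\qedhere
\]
\end{proof}

For $u\in\inter C$, the dual of the order unit norm is
\begin{equation}\label{norm}
N_g(u):=\max\{g(x)\mid\pm x\leq u\}=\min\{f(u)\mid\pm g\leq f\},
\end{equation}
where the equality is standard conic duality. This is a norm in $g\in V^*$, and it is monotone and positively homogeneous in $u$. Given $a\in C$, we call $b\in C$ \emph{opposite} to $a$ if $a+b\in\inter C$. We then put
$$
\nu_g^b(\lambda):=N_g(\lambda a+\lambda^{-1}b)\qquad(\lambda>0).
$$
The point $a$ will always be clear from the context. By monotonicity,
\begin{equation}\label{harnack}
\nu_g^b(\lambda)\leq\max(\lambda/\mu,\mu/\lambda)\,\nu_g^b(\mu).
\end{equation}

\begin{proposition}\label{convex}
Assume $(T_\alpha)$, and let $\tau:=(1+\sin\alpha)/\cos\alpha>1$. Then for all opposite $a,b\in C$, all $g\in V^*$ and all $\lambda>0$, the sequence $\bigl(\nu_g^b(\tau^j\lambda)\bigr)_{j\in\Z}$ is convex.
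\end{proposition}

\begin{proof}
After rescaling $a$ and $b$, it is enough to show $2\nu_g^b(1)\leq\nu_g^b(\tau)+\nu_g^b(\tau^{-1})$. Let $\pm x\leq a+b$, and let $f_1,f_2\in V^*$ both dominate $\pm g$. Put $f=\frac12(f_1+f_2)$ and $d=\frac12(f_1-f_2)$. Then $(x,b-a,a+b)$ is a square in $C$, and $(g+d,g-d,f)$ is a square in $C^*$. For these, \eqref{T} reads
$$
2g(x)\cos\alpha+2d(b-a)\sin\alpha\leq2f(a+b).
$$
Since $(1-\sin\alpha)/\cos\alpha=\tau^{-1}$, this is the same as
$$
2g(x)\leq f_1(\tau a+\tau^{-1}b)+f_2(\tau^{-1}a+\tau b).
$$
Now optimize over $x,f_1,f_2$, using \eqref{norm}.
\end{proof}

\begin{example}
Let $C$ be the circular cone of positive semidefinite real $2\times2$-matrices, let $a,b$ be the two diagonal matrix units, and let $g$ be the off-diagonal entry. Then $\nu_g^b\equiv1$. Next let $C=\{(s_0,s_1,t)\mid|s_0|+|s_1|\leq t\}$, with $a=\frac12(1,0,1)$, $b=\frac12(-1,0,1)$ and $g=s_1$. Then $\nu_g^b(\lambda)=\min(\lambda,\lambda^{-1})$, and convexity fails for every $\tau$.
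\end{example}

\section{The Dual Cone Seen from an Extreme Ray}\label{sec_ray}

Throughout this section, $C$ has property $(T_\alpha)$ for some $\alpha$, and $\tau$ is as in Proposition~\ref{convex}. We look at $C^*$ in the affine chart defined by a point of $C$ of the following kind.

\begin{definition}
A point $0\neq a\in C$ is \emph{round} if there are $p,e\in C^*$ with $C\cap\ker p=\R_{\geq0}\,a$, such that
\begin{equation}\label{round}
\pm g\leq|g|\,(\lambda p+\lambda^{-1}e)\qquad\text{for all $\lambda>0$ and all $g\in V^*$ with $g(a)=0$.}
\end{equation}
\end{definition}

Positive multiples of round points are round. The next lemma holds for every proper cone.

\begin{lemma}\label{span}
The round points span $V$.
\end{lemma}

\begin{proof}
Choose $e\in\inter C^*$ and consider the compact base $B=\{x\in C\mid e(x)=1\}$. Let $a\in B$ be a farthest point of $B$ from some $y\in V$. For $x\in B$, the inequality $|x-y|\leq|a-y|$ means
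$$
|x-a|^2\leq2\,(y-a)\cdot(x-a).
$$
The right-hand side agrees on $B$ with a linear functional $p$, and $C\cap\ker p=\R_{\geq0}\,a$. If $g(a)=0$, then $|g(x)|\leq|g|\sqrt{p(x)}\leq|g|(\lambda p(x)+\lambda^{-1})$ on $B$. So $a$ is round.

Let $0\neq v\in V$. After changing its sign, $v\cdot x>0$ for some $x\in B$. For large $R$, every farthest point $a$ from $-Rv$ then satisfies $v\cdot a>0$. So no $v\neq0$ is orthogonal to all round points.
\end{proof}

We now fix a round point $a$, and put
$$
Y:=\{g\in V^*\mid g(a)=0\},\qquad P:=Y\cap C^*.
$$
Let $b$ be opposite to $a$, and let $g\in Y$. By \eqref{round},
$$
\nu_g^b(\lambda)\leq|g|\left(p(b)+e(a)+\lambda^{-2}e(b)\right),
$$
which stays bounded for $\lambda\to\infty$. The convex sequence $\nu_g^b(\tau^j\lambda)$ is therefore \emph{non-increasing} in $j$, and we can define
\begin{equation}\label{limit}
n_g^b(\lambda):=\lim_{j\to\infty}\nu_g^b(\tau^j\lambda)\ \leq\ \nu_g^b(\lambda).
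\end{equation}
This is a seminorm in $g\in Y$. We have $n_g^b(\tau\lambda)=n_g^b(\lambda)$, so \eqref{harnack} shows that $n_g^b$ is either identically zero or bounded away from zero. Which case occurs does not depend on $b$. Indeed, if $b'$ is also opposite to $a$, then $b'\leq c(a+b)$ for some $c\geq 1$, and thus $\nu_g^{b'}(\lambda)\leq2c\,\nu_g^b(\lambda)$ for $\lambda\geq1$. We obtain subspaces
$$
Z:=\{g\in Y\mid n_g^b=0\},\qquad U:=\{x\in V\mid g(x)=0\text{ for all }g\in Z\}
$$
that are annihilators of each other, and $a\in U$. For $g\in P$ we have $\nu_g^b(\lambda)=\lambda^{-1}g(b)$, and hence $P\subseteq Z$.

\begin{lemma}\label{liouville}
Let $b$ be opposite to $a$.
\begin{itemize}
\item[(a)] For $g\in Y$, the function $n_g^b$ depends only on $g|_U$ and on the class of $b$ modulo $U$.
\item[(b)] Let $g_i\to g$ in $Y$ and $\lambda_i\to0$. If $\nu_{g_i}^b(\lambda_i)$ is bounded, then $\nu_g^b=n_g^b$.
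\end{itemize}
\end{lemma}

\begin{proof}
(a) The claim about $g$ holds since $Z$ is the kernel of the seminorms. Let $b'=b+x$ be opposite to $a$, with $x\in U$, and let $\epsilon>0$. We claim that $x\leq\mu a+\epsilon b$ for some $\mu>0$. Otherwise there are $f_\mu\in C^*$ with $f_\mu(a+b)=1$ and $f_\mu(x)>\mu f_\mu(a)+\epsilon f_\mu(b)$. An accumulation point $f$ for $\mu\to\infty$ lies in $P$ and satisfies $f(x)\geq\epsilon$, which contradicts $P\subseteq Z$. It follows that
$$
\lambda a+\lambda^{-1}b'\leq(1+\epsilon)(\lambda a+\lambda^{-1}b)
$$
for all large $\lambda$. Thus $n_g^{b'}\leq n_g^b$, and equality holds by symmetry.

(b) Let $\nu_{g_i}^b(\lambda_i)\leq c$, and fix $\lambda>0$. For large $i$ there is $j\geq0$ with $\lambda\leq\tau^j\lambda_i<\tau\lambda$. Then \eqref{harnack} and monotonicity in $j$ give
$$
\nu_{g_i}^b(\lambda)\leq\tau\,\nu_{g_i}^b(\tau^j\lambda_i)\leq\tau c.
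$$
So $\nu_g^b\leq\tau c$ on all of $(0,\infty)$. A bounded convex sequence indexed by $\Z$ is constant, which gives equality in \eqref{limit}.
\end{proof}

Next we slice the chart $\{f\in C^*\mid f(a)=1\}$ according to the restriction to $U$. Let
$$
E:=\{\eta\in U^*\mid\eta(a)=1\},\qquad E_0:=\{\xi\in U^*\mid\xi(a)=0\},\qquad\Omega:=\inter C+U,
$$
and for $\eta\in E$ and $z\in\Omega$ put
$$
\Sigma_\eta:=\{f\in C^*\mid f|_U=\eta\},\qquad k(\eta,z):=\inf\{f(z)\mid f\in\Sigma_\eta\}.
$$
Note that $\Omega$ is an open convex cone, and that $k$ is convex in $\eta$ and concave in $z$.

\begin{lemma}\label{duality}
For $\eta\in E$ and $z\in\Omega$, the infimum $k(\eta,z)$ is finite and attained. Moreover, there is $b\in C\cap(z+U)$, opposite to $a$, such that
\begin{equation}\label{slack}
f(b)=f(z)-k(\eta,z)\qquad\text{for all }f\in\Sigma_\eta.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $\Sigma_\eta$ meets $\inter C^*$. Otherwise $\eta$ can be separated from the image of $\inter C^*$ in $U^*$, which is an open convex cone. This gives $0\neq x\in C\cap U$ with $\eta(x)\leq0$. But $p\in P\subseteq Z$, so $p(x)=0$, and $x$ is a positive multiple of $a$. This contradicts $\eta(a)=1$.

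Write $z=u+x'$ with $u\in\inter C$ and $x'\in U$. On $\Sigma_\eta$ we have $f(z)=f(u)+\eta(x')$, so the infimum is attained by compactness. Since the conic program defining $k$ is strictly feasible, its dual has an optimal solution with the same value. That is, there is $x\in U$ with $b:=z+x\in C$ and $k(\eta,z)=-\eta(x)$. This proves \eqref{slack}. Finally, let $f\in C^*$ vanish at $a+b$. Then $f\in P\subseteq Z$, so $f(u)=f(b)=0$, and thus $f=0$. Hence $a+b\in\inter C$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{siegel}
There is a polynomial map $E\to V^*$, $\eta\mapsto q_\eta$, of degree at most two, such that $\Sigma_\eta=q_\eta+P$ for all $\eta\in E$.
\end{theorem}

\begin{proof}
We proceed in three steps.

{\it Step 1}: We show that $k(\eta,\cdot)$ is linear on $\Omega$ for every $\eta$. Assume it is not, and abbreviate it by $k$. Being concave and positively homogeneous, $k$ then lies strictly above its chord at the midpoint of some segment $\{z_0+tw\mid-1\leq t\leq1\}\subseteq\Omega$. For small $\gamma>0$, the same is true for the function $t\mapsto k(z_0+tw)+\gamma t^2/2$. The difference between this function and its chord thus has a maximum at some $t_0\in(-1,1)$. For $z=z_0+t_0w$ and all small $h>0$ we obtain
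\begin{equation}\label{curved}
k(z+hw)+k(z-hw)\leq2k(z)-\gamma h^2.
\end{equation}
Choose $b$ for $(\eta,z)$ as in Lemma~\ref{duality}. Let $f_\pm\in\Sigma_\eta$ attain $k(z\pm hw)$, and put
$$
m_h:=\tfrac12(f_++f_-)\in\Sigma_\eta,\qquad g_h:=\tfrac12(f_--f_+)\in Z.
$$
Then $\pm g_h\leq m_h$, and the left-hand side of \eqref{curved} equals $2m_h(z)-2h\,g_h(w)$. Together with \eqref{slack} this gives
$$
0\leq m_h(b)\leq h\,g_h(w)-\gamma h^2/2.
$$
In particular $h\leq2|g_h||w|/\gamma$, so that $g_h\neq0$, and
$$
\nu_{g_h}^b(h)\leq h\,m_h(a)+h^{-1}m_h(b)\leq(2/\gamma+1)\,|w|\,|g_h|.
$$
Let $g\in Z$ be an accumulation point of the unit vectors $g_h/|g_h|$ for $h\to0$. Lemma~\ref{liouville}(b) yields $N_g(a+b)=n_g^b(1)=0$, which is impossible for $g\neq0$.

So there is $q_\eta\in V^*$ with $k(\eta,z)=q_\eta(z)$ on $\Omega$. For $f\in\Sigma_\eta$, the functional $f-q_\eta$ is nonnegative on $\Omega$, and hence lies in $C^*$ and vanishes on $U$. Thus $f-q_\eta\in P$. If $f$ attains $k(\eta,z)$, then $f-q_\eta$ also vanishes at a point of the open set $\Omega$, so $f=q_\eta$. This proves $\Sigma_\eta=q_\eta+P$. Since $\Omega$ spans $V$ and each $k(\cdot,z)$ is finite and convex, the map $\eta\mapsto q_\eta$ is locally Lipschitz.

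{\it Step 2}: We fix $z\in\Omega$, and bound the second differences
$$
\Delta(\eta,\xi):=\tfrac12k(\eta+\xi,z)+\tfrac12k(\eta-\xi,z)-k(\eta,z)\qquad(\eta\in E,\ \xi\in E_0)
$$
from below. For $g\in Y$ with $g|_U=\xi$, and for $b\in C\cap(z+U)$ opposite to $a$, put
$$
\kappa(\xi):=\sup_{\lambda>0}\left(\lambda\,n_g^b(\lambda)-\lambda^2\right).
$$
By Lemma~\ref{liouville}(a), this depends neither on $g$ nor on $b$. For $\xi\neq0$ we have $\kappa(\xi)>0$, since then $n_g^b$ is bounded away from zero.

Given $\eta$ and $\xi$, choose $b$ for $(\eta,z)$ as in Lemma~\ref{duality}, and let
$$
m:=\tfrac12(q_{\eta+\xi}+q_{\eta-\xi})\in\Sigma_\eta,\qquad g:=\tfrac12(q_{\eta+\xi}-q_{\eta-\xi}).
$$
Then $g|_U=\xi$ and $\pm g\leq m$, and $m(b)=\Delta(\eta,\xi)$ by \eqref{slack}. Therefore
\begin{equation}\label{estimate}
\lambda\,n_g^b(\lambda)\leq\lambda\,\nu_g^b(\lambda)=N_g(\lambda^2a+b)\leq\lambda^2+\Delta(\eta,\xi)
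\end{equation}
for all $\lambda>0$. We conclude
\begin{equation}\label{lower}
\Delta(\eta,\xi)\geq\kappa(\xi)\qquad\text{for all }\eta\in E,\ \xi\in E_0.
\end{equation}
In particular, $k(\cdot,z)$ is strictly convex.

{\it Step 3}: We show that equality holds in \eqref{lower}. By Alexandrov's theorem (see \cite{schn}), the convex function $k(\cdot,z)$ has a second order expansion almost everywhere. By continuity it is enough to consider such a point $\eta$. Again choose $b=z+x$ for $(\eta,z)$ as in Lemma~\ref{duality}, so that $q_\eta(b)=0$. Fix $\xi\neq0$, and let
$$
g_h:=\frac{q_{\eta+h\xi}-q_{\eta-h\xi}}{2h}.
$$
These functionals restrict to $\xi$ on $U$, and they stay bounded for $h\to0$. The last inequality in \eqref{estimate}, applied with $h\xi$ in place of $\xi$ and with $\lambda=h$, gives
$$
\nu_{g_h}^b(h)\leq1+h^{-2}\Delta(\eta,h\xi),
$$
which is bounded as well. By Lemma~\ref{liouville}(b), an accumulation point $g$ satisfies $g|_U=\xi$ and $\nu_g^b=n_g^b$. Consequently
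\begin{equation}\label{legendre}
N_g(\mu a+b)\leq\mu+\kappa(\xi)\qquad\text{for all }\mu>0.
\end{equation}

We turn this into a single functional dominating $\pm g$. For $r>0$ let
$$
c(r):=\inf\{f(b)\mid\pm g\leq f,\ f(a)=r\}.
$$
The function $c$ is convex. It is finite by \eqref{round}, and the infimum is attained since $a+b\in\inter C$. It is non-increasing, since we can add positive multiples of $q_\eta$ to $f$. Let $-\mu_0\leq0$ be a subgradient of $c$ at $r=1$. Then
$$
\mu_0f(a)+f(b)\geq\mu_0+c(1)\qquad\text{whenever }\pm g\leq f,
$$
where for $f(a)=0$ we first add a small multiple of $q_\eta$. Hence $N_g(\mu a+b)\geq\mu_0+c(1)$ for all $\mu>\mu_0$, and \eqref{legendre} implies $c(1)\leq\kappa(\xi)$. So there is $f$ with
$$
\pm g\leq f,\qquad f(a)=1,\qquad f(b)\leq\kappa(\xi).
$$

Let $\eta':=f|_U$. Then $f\pm g\in\Sigma_{\eta'\pm\xi}$, and thus $f(z)\geq k(\eta',z)+\Delta(\eta',\xi)$. Adding $f(x)=\eta'(x)$, we get
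$$
\kappa(\xi)\geq f(b)\geq q_{\eta'}(b)+\Delta(\eta',\xi).
$$
In view of \eqref{lower}, this forces $q_{\eta'}(b)=0$ and $\Delta(\eta',\xi)=\kappa(\xi)$. But the function $\zeta\mapsto q_\zeta(b)=k(\zeta,z)+\zeta(x)$ on $E$ is nonnegative and strictly convex, and it vanishes at $\eta$. So $\eta'=\eta$, and equality holds in \eqref{lower}.

We have shown that the second differences of $k(\cdot,z)$ do not depend on the base point. The same is then true for its mollifications, which therefore have constant Hessian. In the limit, $k(\cdot,z)$ is a polynomial of degree at most two. Since $\Omega$ spans $V$, so is $\eta\mapsto q_\eta$.
\end{proof}

\section{The Automorphisms of the Cone}

A paraboloid can be dilated and reflected about each of its points. This is all that we need from Theorem~\ref{siegel}.

\begin{proposition}\label{dilation}
Assume $(T_\alpha)$ for some $\alpha$. Let $u\in\inter C$, and let $a$ be a round point, scaled such that $b:=u-a\in\partial C$. Then there is a decomposition $V=\R a\oplus V_1\oplus V_0$ with $b\in V_0$, such that
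$$
D_t:=t^2\,{\rm id}_{\R a}\oplus t\,{\rm id}_{V_1}\oplus{\rm id}_{V_0}
$$
lies in ${\rm Aut}(C)$ for every real $t\neq0$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sec_ray}. Choose $0\neq f\in C^*$ with $f(b)=0$. Then $f(a)=f(u)>0$, so we can assume $f(a)=1$. Let $\eta:=f|_U$. Since $0\leq q_\eta\leq f$, we have $q_\eta(b)=0$. By Theorem~\ref{siegel},
$$
q_{\eta+\xi}=q_\eta+L(\xi)+Q(\xi)\qquad(\xi\in E_0)
$$
with $L$ linear and $Q$ homogeneous quadratic. Restricting to $U$ shows $L(\xi)|_U=\xi$ and $Q(\xi)\in Z$. Hence
$$
V^*=\R q_\eta\oplus L(E_0)\oplus Z.
$$
The nonnegative function $\xi\mapsto q_{\eta+\xi}(b)$ vanishes at $0$, and so $L(\xi)(b)=0$ for all $\xi$.

Let $D_t^*$ act on the three summands by $t^2$, $t$ and $1$. For $\xi\in E_0$ and $p'\in P\subseteq Z$,
$$
D_t^*(q_{\eta+\xi}+p')=t^2q_{\eta+\xi/t}+p'\in C^*.
$$
The elements $q_{\eta+\xi}+p'$ are exactly those in $C^*$ that take the value $1$ at $a$, and their positive multiples are dense in $C^*$. So $D_t^*$ and its inverse $D_{1/t}^*$ both preserve $C^*$, and the adjoint $D_t$ is an automorphism of $C$. In the dual decomposition of $V$, the first summand is spanned by $a$, because $L(E_0)\oplus Z$ vanishes at $a$. The last summand contains $b$, because $q_\eta$ and $L(E_0)$ vanish at $b$.
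\end{proof}

We are now ready for the main result.

\begin{theorem}\label{main}
For a proper cone $C$ in a finite-dimensional space, the following are equivalent:
\begin{itemize}
\item[(i)] $C$ is symmetric.
\item[(ii)] $C$ has property $(T_\alpha)$ for all $\alpha\in(0,\pi/2)$.
\item[(iii)] $\beta(C)\leq2\sqrt2$.
\item[(iv)] $C$ has property $(T_\alpha)$ for some $\alpha\in(0,\pi/2)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii) is Proposition~\ref{easy}, and (ii)$\Rightarrow$(iii)$\Rightarrow$(iv) is clear.

(iv)$\Rightarrow$(i): We use the characteristic function
$$
\varphi(x):=\int_{C^*}\exp(-f(x))\,df\qquad(x\in\inter C),
$$
see \cite[Section~I.3]{fk}. It is smooth and satisfies $\varphi(Ax)=|\det A|^{-1}\varphi(x)$ for $A\in{\rm Aut}(C)$. Fix $u\in\inter C$. The Hessian of $\log\varphi$ at $u$ is an inner product $\langle\cdot,\cdot\rangle$ on $V$. Moreover, $\langle u,\cdot\rangle$ is the negative of the derivative of $\log\varphi$ at $u$, and lies in $\inter C^*$. So $u$ is also an interior point of
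$$
C':=\{y\in V\mid\langle x,y\rangle\geq0\text{ for all }x\in C\}.
$$

The maps $D_t$ from Proposition~\ref{dilation} are self-adjoint for this inner product. Indeed, $D_{-1}$ fixes $u=a+b$ and is therefore orthogonal, which shows $V_1\perp\R a\oplus V_0$. For $y\in V_0$ and small $s$ we have
$$
\log\varphi(t^2a+b+sy)=\log\varphi(u+sy)-\log|\det D_t|.
$$
The mixed derivative at $(s,t)=(0,1)$ gives $\langle a,y\rangle=0$.

By Lemma~\ref{span} there is a basis $a_1,\ldots,a_d$ of $V$ consisting of round points, and we scale them such that $u-a_i\in\partial C$. Let $\Gamma$ be the group generated by the corresponding maps $D_t^{(i)}$. It preserves $C$. Being generated by self-adjoint maps, it also preserves $C'$. The map
$$
(t_1,\ldots,t_d)\mapsto D_{t_1}^{(1)}\cdots D_{t_d}^{(d)}u
$$
has the partial derivatives $2a_1,\ldots,2a_d$ at $(1,\ldots,1)$. Thus the orbit $\Gamma u$ contains a neighborhood of $u$, and hence a set $\{x\mid(1-\epsilon)u\leq x\leq(1+\epsilon)u\}$ with $\epsilon>0$. By invariance, it contains the set
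$$
\{x\mid(1-\epsilon)y\leq x\leq(1+\epsilon)y\}
$$
for every $y\in\Gamma u$. So the orbit is both open and closed in the connected set $\inter C$, i.e.~$\Gamma u=\inter C$. The same argument for the order defined by $C'$ shows $\Gamma u=\inter C'$. Hence $C$ is homogeneous and $C=C'$.
\end{proof}

In particular, the CHSH constant takes no value strictly between the classical and the quantum one:

\begin{corollary}\label{tri}
We have $\beta(C)=2$ if $C$ is a simplex cone, $\beta(C)=2\sqrt2$ if $C$ is any other symmetric cone, and $\beta(C)>2\sqrt2$ in all remaining cases.
\end{corollary}

\begin{proof}
For an orthant, use $|x_0+x_1|+|x_0-x_1|\leq2u$ in each coordinate. Any other symmetric cone comes from a Jordan algebra with a simple summand of rank at least two. So there are orthogonal primitive idempotents $c_1,c_2$, and an element $x_1$ of their joint Peirce space with $x_1^2=c_1+c_2=:u$ \cite[Chapter~IV]{fk}. With $x_0:=c_1-c_2$ we have $x_0^2=u$ and $(x_0\pm x_1)^2=2u$. Identify $V^*$ with $V$ by the trace form, and take $f=u$ and $g_j=(x_0+(-1)^jx_1)/\sqrt2$. This shows $\beta(C)\geq2\sqrt2$. The rest is Theorem~\ref{main}.
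\end{proof}

\begin{example}
It is essential that $f$ varies. Let $C$ be the cone over a regular octagon centered at the origin, and fix $f$ to be the standard order unit. The extreme points of $\{g\mid\pm g\leq f\}$ are $\pm f$ and the vertices of the polar octagon. The CHSH expression can be written as
$$
(g_0+g_1)(x_0)+(g_0-g_1)(x_1).
$$
It is at most $2f(u)$ if one of the $g_j$ is $\pm f$. For two vertices it is at most $(\Vert g_0+g_1\Vert+\Vert g_0-g_1\Vert)f(u)$, where the norm has the polar octagon as its unit ball. The sum of the norms is $2$ for equal or antipodal vertices, $\sqrt2+\sqrt2$ for perpendicular ones, and $2+2\tan(\pi/8)=2\sqrt2$ otherwise. So Tsirelson's bound holds for this $f$, although $C$ is not symmetric. See \cite{jgbb, sb} for more on polygons.
\end{example}

For homogeneous cones, on the other hand, one order unit is enough:

\begin{corollary}
Let $C$ be homogeneous, and assume that Tsirelson's bound holds for all squares in $C$ and all squares $(g_0,g_1,f)$ in $C^*$ with one fixed $f\in\inter C^*$. Then $C$ is symmetric.
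\end{corollary}

\begin{proof}
The dual of a homogeneous cone is homogeneous \cite{vin}. So the bound holds for all $f\in\inter C^*$, and by continuity for all $f\in C^*$.
\end{proof}

\section{Inclusion and Factorization of Squares}\label{sec_app}

We now apply Theorem~\ref{main} to the two problems from the introduction. The first one is the two-parameter case of the cube problem of Ben-Tal and Nemirovski \cite{bn}, posed for a general cone.

\begin{problem}
What is the largest $\rho(C)$ such that $(\rho x_0,\rho x_1,u)\in\mathcal S^{\min}(C)$ holds for all $0\leq\rho\leq\rho(C)$ and all $(x_0,x_1,u)\in\mathcal S^{\max}(C)$?
\end{problem}

For positive semidefinite matrices of size at least two, the answer is $1/\sqrt2$ \cite{busch, pss}. The connection between such constants and Bell inequalities is well known \cite{bjn, sb}, and we include the short argument.

\begin{corollary}\label{scaling}
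We have $\rho(C)=1$ for simplex cones, $\rho(C)=1/\sqrt2$ for all other symmetric cones, and $1/2\leq\rho(C)<1/\sqrt2$ for all cones that are not symmetric.
\end{corollary}

\begin{proof}
The dual cone of $\mathcal S^{\min}(C)$ consists of the triples $(h_0,h_1,f)$ with $f\pm h_0\pm h_1\in C^*$ for all signs. This says that $(g_0,g_1,f):=(h_0+h_1,h_0-h_1,f)$ is a square in $C^*$. Since
$$
2h_0(x_0)+2h_1(x_1)=g_0(x_0+x_1)+g_1(x_0-x_1),
$$
the bipolar theorem gives $\rho(C)=2/\beta(C)$. Now apply Corollary~\ref{tri} and Remark~\ref{basic}.
\end{proof}

For the second problem, let $C_\square\subseteq\R^3$ be the cone generated by $(\pm1,0,1)$ and $(0,\pm1,1)$. A \emph{Lorentz cone} is a cone over a Euclidean ball of any dimension, including zero. A pair of proper cones $(C_1,C_2)$ has the \emph{Lorentz factorization property} \cite{alm} if every positive map from $C_1$ to $C_2$ is a finite sum of compositions $C_1\to L\to C_2$ of positive maps, where each $L$ is a Lorentz cone.

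\begin{problem}
For which cones $C$ does $(C_\square,C)$ have the Lorentz factorization property?
\end{problem}

\begin{theorem}\label{lfp}
For a proper cone $C$, the following are equivalent:
\begin{itemize}
\item[(i)] $C$ is symmetric.
\item[(ii)] $(C_\square,C)$ has the Lorentz factorization property.
\item[(iii)] $(C,C_\square)$ has the Lorentz factorization property.
\end{itemize}
\end{theorem}

\begin{proof}
A linear map $\R^3\to V$ sends $C_\square$ into $C$ if and only if the images $(x_0,x_1,u)$ of the standard basis form a square in $C$. So (ii) says that every square in $C$ is a sum of images of squares in Lorentz cones under positive maps.

(ii)$\Rightarrow$(i): Fix a square in $C^*$. Its pullback along a positive map $L\to C$ is a square in $L^*$. Lorentz cones are symmetric, so by Proposition~\ref{easy} the inequality \eqref{T} holds for the image of every square in $L$. The inequality is linear in $(x_0,x_1,u)$, and thus holds for all squares in $C$. By Theorem~\ref{main}, $C$ is symmetric.

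(i)$\Rightarrow$(ii): This direction is due to \cite{alm}, and we recall an argument for completeness. Let $(x_0,x_1,u)$ be a square in $C$. Faces of symmetric cones are symmetric, so we can pass to the face generated by $u$ and assume $u=\one$. By the spectral theorem and convexity, we can assume $x_0^2=x_1^2=\one$. The unital subalgebra generated by two elements is isomorphic to a Jordan algebra of Hermitian matrices, by the Shirshov--Cohn Theorem \cite[Section~7.2]{hos}. The matrix $x_0x_1+x_1x_0$ commutes with $x_0$ and $x_1$. For each of its spectral projections $c_i$, the elements $c_i$, $c_ix_0$ and $c_ix_1$ therefore lie in the subalgebra. Every linear combination of $c_ix_0$ and $c_ix_1$ squares to a multiple of $c_i$. So the three elements span a subalgebra whose cone of squares is a Lorentz cone contained in $C$. Now
$$
(x_0,x_1,\one)=\sum_i(c_ix_0,c_ix_1,c_i)
$$
is the desired decomposition.

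Finally, $C_\square$ and all Lorentz cones are isomorphic to their duals. Taking adjoints thus shows that (iii) is the same as (ii) for $C^*$, and $C^*$ is symmetric if and only if $C$ is.
\end{proof}

\begin{remark}
(i) The proof of (ii)$\Rightarrow$(i) works equally well for limits of sums, and for factorizations through arbitrary symmetric cones. So if all squares in $C$ can be approximated by images of squares of Hermitian matrices under positive maps, with no bound on the matrix size, then $C$ is symmetric.

(ii) Finite dimension is used for the existence of round points, for the compactness arguments, and for Alexandrov's theorem. We do not know whether an order unit space of infinite dimension that obeys Tsirelson's bound in the above sense must have a Jordan algebra as its bidual.
\end{remark}

\end{document}
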